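\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Rigidity of Static Black Holes with a Conformal Infinity of Constant Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider conformally compact static vacuum black holes of any dimension whose conformal infinity has constant nonpositive scalar curvature. We show that a horizon component of largest surface gravity has Yamabe constant at least that of infinity, with equality only for the Kottler metrics. This proves the uniqueness of the hyperbolic Kottler black holes for every mass in spacetime dimensions four and five, and of the planar black holes in every dimension. For positive curvature at infinity we prove the sharp Hawking--Page bound on the surface gravity, with rigidity.
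\end{abstract}

\section{Introduction}

Static vacuum black holes are well understood when the cosmological constant is zero \cite{isr,bm}. Much less is known when it is negative. Anti-de Sitter space, which has no horizon, was characterized in \cite{bgh,qin,wan}. Chru\'sciel and Simon \cite{cs} took up the uniqueness problem for the Kottler black holes in space dimension three. For a hyperbolic conformal infinity they proved a gradient estimate, valid when the comparison black hole has mass $m\le 0$. Lee and Neves \cite{ln} combined it with a Penrose inequality to prove uniqueness in that range, and Borghini \cite{bor} later gave an elementary proof. Recently Harvie and Wang \cite{hw}, also in dimension three, treated the toroidal black holes and the spherical black hole of least surface gravity. For hyperbolic black holes with $m>0$ their result is conditional on an unproved Penrose inequality, and to our knowledge this case has remained open. We settle it here, by an inequality that holds in all dimensions.

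For round or flat conformal infinities, Anderson \cite{and} has put forward a different approach, based on extending Killing fields from the boundary. We do not use it, and it gives no information for hyperbolic surfaces, which have no Killing fields. Einstein fillings of $S^1\times S^{n-1}$ with a long circle are studied, without assuming staticity, in \cite{cyz}.

We first fix the class of spaces.

\begin{definition}
Let $\bar M$ be a compact connected manifold of dimension $n\ge3$. Suppose its boundary is the disjoint union of nonempty closed hypersurfaces $H$ and $S$, with $S$ connected, and put $M=\bar M\setminus S$. Let $g$ be a smooth metric and $V$ a smooth function on $M$, with $V=0$ on $H$ and $V>0$ elsewhere. We call $(M,g,V)$ a \emph{conformally compact static black hole} if
\begin{equation}\label{static}
\nabla^2V=V(Ric+ng),\qquad \Delta V=nV,
\end{equation}
and if, near $S$, the function $\rho=1/V$ extends to a $C^2$ defining function and $\bar g=\rho^2g$ extends to a $C^2$ metric. We call $H$ the \emph{horizon} and $(S,h)$, with $h=\bar g|_{TS}$, the \emph{conformal infinity}.
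\end{definition}

Equations (\ref{static}) say that $-V^2d\tau^2+g$ is Einstein with constant $-n$. On each component of $H$, $|\nabla V|$ is a positive constant, called the \emph{surface gravity}. Throughout, $\kappa$ is the largest surface gravity, $\Sigma$ is a component of $H$ on which it is attained, and $\gamma$ is the induced metric on $\Sigma$.

For $b>0$ and $l\in\mathbb R$ put
\begin{equation}\label{model}
m=\tfrac12 b^{n-2}(l+b^2),\quad f(r)=l+r^2-\frac{2m}{r^{n-2}},\quad K(b,l)=\frac{nb^2+(n-2)l}{2b}.
\end{equation}
Then $f(b)=0$ and $f'(b)=2K(b,l)$. We call $(b,l)$ \emph{admissible} if $K(b,l)>0$. If $(b,l)$ is admissible and $Ric_h=(n-2)l\,h$, then
$$ g=\frac{dr^2}{f}+r^2h,\qquad V=\sqrt f,\qquad r\ge b, $$
is the \emph{Kottler black hole} with parameters $(b,l)$. It has mass $m$ and surface gravity $K(b,l)$. For $l=-1$, positive mass means surface gravity greater than $1$.

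The Yamabe constant $Y(N,[\gamma])$ of a closed connected manifold of dimension $d\ge2$ is the infimum of $Vol^{(2-d)/d}\int_NR$ over the conformal class. For $d=2$ it equals $4\pi\chi(N)$. Our main result is the following.

\begin{theorem}\label{main}
Let $(M^n,g,V)$, $n\ge3$, be a conformally compact static black hole such that the scalar curvature $R_h$ is constant and nonpositive. Then
$$ Y(\Sigma,[\gamma])\ge Y(S,[h]). $$
Equality holds if and only if $(M,g,V)$ is a Kottler black hole.
\end{theorem}

There is no restriction on $\kappa$. That $H$ is connected and $h$ is Einstein is part of the conclusion in the case of equality.

\begin{cor}\label{cor}
Under the hypotheses of Theorem \ref{main}, $(M,g,V)$ is a Kottler black hole in each of the following cases:
\begin{enumerate}
\item $n=3$ and $\chi(\Sigma)\le\chi(S)$;
\item $n=4$, $(S,h)$ is orientable and hyperbolic, and $\Sigma$ is diffeomorphic to $S$;
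\item $n=5$, $h$ is K\"ahler--Einstein with $R_h<0$, and $\Sigma$ is diffeomorphic to $S$;
\item $n\ge3$, $R_h=0$, and $\Sigma$ admits no metric of positive scalar curvature, for instance $\Sigma$ is a torus;
\item $n\ge3$ and $(\Sigma,\gamma)$ is conformal to $(S,h)$.
\end{enumerate}
\end{cor}

The same estimates apply when the curvature at infinity is positive. They show that the minimal temperature found by Hawking and Page \cite{hp} in the Schwarzschild--anti-de Sitter family bounds all static solutions.

\begin{theorem}\label{pos}
Let $(M^n,g,V)$, $n\ge3$, be a conformally compact static black hole with $R_h\ge(n-1)(n-2)$. Then $\kappa\ge\sqrt{n(n-2)}$. With $a=\frac1n\big(\kappa+\sqrt{\kappa^2-n(n-2)}\big)$ we also have
$$ R_\gamma\ge\frac{(n-1)(n-2)}{a^2},\qquad Vol(\Sigma)\le a^{n-1}Vol(S). $$
If equality holds in any of these three inequalities (at a single point, for the second), then $(M,g,V)$ is the Kottler black hole with parameters $(a,1)$.
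\end{theorem}

For $n=3$, Theorem \ref{pos} and case 4 of the Corollary overlap with \cite{hw}. We do not prove uniqueness of the spherical black holes when $\kappa>\sqrt{n(n-2)}$. For real hyperbolic $S$ and $n\ge5$, uniqueness for all horizons diffeomorphic to $S$ would follow from Schoen's conjecture that hyperbolic metrics maximize the Yamabe constant, and we do not prove that either. All our hypotheses on the horizon refer to a component of largest surface gravity.

The formulation in terms of Yamabe constants was suggested by Dutta's rigidity theorem for hyperbolic space \cite{dut}, which builds on \cite{st} and was developed further in \cite{dj,lqs}. There, comparison for a distance function bounds both the scalar curvature and the volume of a limiting level set. The two bounds combine into a scale invariant bound on its Yamabe quotient, and the extremal case forces a warped product. We prove analogous bounds on the level set $V=0$, with the lapse $V$ in place of the distance.

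What is needed is a comparison for $V$ that is sharp on every Kottler black hole. In Section 2 we find the behavior of $|\nabla V|^2$ at infinity and at the horizon. In Section 3 we bound it by its value in a model. The maximum principle of \cite{cs} has a term of the wrong sign when $m>0$. We avoid it by sliding through the two parameter family (\ref{model}), taking $l$ slightly smaller than the curvature at infinity so that contact cannot occur there. Section 4 derives the scalar curvature and volume bounds, and Section 5 turns them into the Yamabe inequality. For $n=3$ and $m\le0$ these two steps, with Gauss--Bonnet, are the argument of \cite{bor}. Section 6 treats equality.

\section{Asymptotic Bounds on the Lapse Function}

We write $W=|\nabla V|^2$. The function $V$ is proper on $M$, and (\ref{static}) gives $R=-n(n-1)$. The first two Lemmas are standard, and we include their proofs.

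\begin{lem}\label{inf}
The function $V^2-W$ extends continuously to $S$, where it equals $R_h/((n-1)(n-2))$.
\end{lem}

\begin{proof}
The formulas for a conformal change, together with (\ref{static}), give
$$ \overline{Ric}=(n-1)\Big(\frac{\nabla^2V}{V}-\frac{W}{V^2}\,g\Big),\qquad \bar\nabla^2\rho=-\frac{\rho}{n-1}\,\overline{Ric}. $$
Taking the trace, $\bar R=n(n-1)(V^2-W)$. So $V^2-W$ extends continuously, and
\begin{equation}\label{drho}
|d\rho|^2_{\bar g}=\frac{W}{V^2}=1-\frac{\rho^2\bar R}{n(n-1)}.
\end{equation}
On $S$ we have $|d\rho|_{\bar g}=1$ and $\bar\nabla^2\rho=0$, so $S$ is totally geodesic. Let $\bar N=\bar\nabla\rho/|d\rho|_{\bar g}$. Along a gradient line of $\rho$,
$$ \frac{d}{d\rho}|d\rho|^2_{\bar g}=2\bar\nabla^2\rho(\bar N,\bar N)=-\frac{2\rho}{n-1}\,\overline{Ric}(\bar N,\bar N). $$
Integrating and comparing with (\ref{drho}), we get $\bar R=n\,\overline{Ric}(\bar N,\bar N)$ on $S$. The Gauss equation now gives $R_h=\bar R-2\overline{Ric}(\bar N,\bar N)=\frac{n-2}{n}\bar R$.
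\end{proof}

\begin{lem}\label{hor}
On each component of $H$, $|\nabla V|$ is a positive constant. Along the normal geodesic from a point of $\Sigma$,
\begin{equation}\label{Wexp}
W=\kappa^2-\tfrac12\big(n(n-3)+R_\gamma\big)V^2+O(V^3).
\end{equation}
\end{lem}

\begin{proof}
The Hopf lemma for $\Delta V=nV$ gives $\nabla V\ne0$ on $H$. By (\ref{static}), $\nabla^2V=0$ on $H$. So $W$ is locally constant on $H$, and $H$ is totally geodesic. Let $N$ be the inward unit normal of $\Sigma$, and $s$ the arclength on the normal geodesic. Then $V=\kappa s+O(s^3)$ and
$$ \partial_sW=2V(Ric+ng)(\nabla V,\partial_s)=2\kappa^2s\,\big(Ric(N,N)+n\big)+O(s^2). $$
Integrate, and use the Gauss equation $R_\gamma=-n(n-1)-2Ric(N,N)$.
\end{proof}

Next we describe $W$ as a function of $V$ in the models. Let $(b,l)$ be admissible and put $p=f'/2$. The function $r^{n-1}p=r^n+(n-2)m$ is increasing, and it is positive at $r=b$. Hence $p>0$ for $r\ge b$, and for $t\ge0$ the equation $f(r)=t^2$ defines $r=r(t)\ge b$. We set
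$$ F_{b,l}(t)=p(r(t))^2. $$
This is positive and smooth in $(t,b,l)$.

\begin{lem}\label{mod}
The function $F=F_{b,l}$ has the following properties.
\begin{enumerate}
\item $F(t)=K(b,l)^2-\frac12\big(n(n-3)+(n-1)(n-2)\,l\,b^{-2}\big)t^2+O(t^4)$ as $t\to0$.
\item $F(t)-t^2\to-l$ as $t\to\infty$, locally uniformly in $(b,l)$. If $m>0$, then $F(t)>t^2-l$ and $F(t)>b^2$ for all $t$.
\item If $l>0$, then $F(\sqrt l\,)=\frac{n^2}{4}(2m)^{2/n}$.
\item The function $y=F'/2$ satisfies $\frac{nt-y}{n-1}=\frac{tp}{r}$ and, for $t>0$,
\begin{equation}\label{ode}
\tfrac12FF''+nty=y^2+\frac{(nt-y)^2}{n-1}+\frac{Fy}{t}.
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $q=f''/2=1-(n-1)(n-2)mr^{-n}$. Then
$$ \frac{dr}{dt}=\frac tp,\qquad y=tq,\qquad \frac pr=\frac{n-q}{n-1},\qquad \frac{dq}{dr}=\frac{n(1-q)}{r}. $$
Since $F$ is a smooth function of $t^2$ with derivative $q$, evaluating $q$ at $r=b$ gives (1). Statement (2) follows from
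$$ F-t^2=-l+2(n-1)m\,r^{2-n}+(n-2)^2m^2r^{2-2n} $$
and from $p>r\ge b$ when $m>0$. At $t=\sqrt l$ we have $r^n=2m$ and $p=nr/2$, which is (3). Finally, the left side of (\ref{ode}) is
$$ p^2q+t^2\Big(\frac{n(1-q)(n-q)}{n-1}+nq\Big)=p^2q+t^2\Big(q^2+\frac{(n-q)^2}{n-1}\Big), $$
and this is the right side.
\end{proof}

\section{Gradient Bound on Function $V$}

From now on $k$ is a real number with $R_h\ge(n-1)(n-2)k$. By Lemma \ref{inf},
\begin{equation}\label{limsup}
\limsup_{V\to\infty}\,(W-V^2)\le-k.
\end{equation}

\begin{lem}\label{smp}
Let $F=F_{b,l}$ with $(b,l)$ admissible, and suppose $W\le F(V)$ on an open set $U\subset M\setminus H$. Then the set of points of $U$ where $W=F(V)$ is open.
\end{lem}

\begin{proof}
Near a point of equality $W>0$. There put $N=\nabla V/|\nabla V|$ and $x=\nabla^2V(N,N)$. Bochner's formula and (\ref{static}) give
\begin{equation}\label{boch}
\tfrac12\Delta W=|\nabla^2V|^2+\frac{Wx}{V}\ \ge\ x^2+\frac{(nV-x)^2}{n-1}+\frac{Wx}{V}.
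\end{equation}
The inequality is Cauchy--Schwarz for the restriction of $\nabla^2V$ to $N^\perp$, whose trace is $nV-x$.

Let $Q=W-F(V)$ and $y=F'(V)/2$. Then $\langle\nabla Q,\nabla V\rangle=2W(x-y)$ and $\frac12\Delta F(V)=\frac12F''W+nVy$. Subtracting (\ref{ode}) from (\ref{boch}), we get
\begin{equation}\label{Qineq}
\Delta Q\ge\Big(\frac{n(x+y-2V)}{(n-1)W}+\frac1V\Big)\langle\nabla Q,\nabla V\rangle+cQ,\qquad c=\frac{F'(V)}{V}-F''(V).
\end{equation}
The coefficients are bounded near the point. Since $Q\le0$, we have $cQ\ge\max(c,0)\,Q$. The strong maximum principle therefore applies, and $Q$ vanishes near the point.
\end{proof}

\begin{rem}
For $n=3$, an inequality of the type (\ref{Qineq}) is the basis of \cite{cs}, following Beig and Simon \cite{bs}. The coefficient $c$ has the sign of $-m$, which is why the weak maximum principle is available only for $m\le0$. Lemma \ref{smp} does not depend on this sign. We exploit that by the classical sliding method, see \cite{bn}.
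\end{rem}

Let $D$ be one of the sets $M$, $\{V\le1\}$, $\{V\ge1\}$. Write $\partial D$ for $H$, $H\cup\{V=1\}$, $\{V=1\}$ respectively. We say that an admissible pair $(b,l)$ is \emph{allowed on} $D$ if $W<F_{b,l}(V)$ on $\partial D$ and, in case $D$ is noncompact, $l<k$. On $H$ the first condition means exactly that $K(b,l)>\kappa$.

\begin{lem}\label{slide}
\begin{enumerate}
\item Fix $l$, with $l<k$ if $D$ is noncompact. Then $W<F_{b,l}(V)$ on $D$ for all large $b$.
\item Let $(b_\tau,l_\tau)$, $0\le\tau\le1$, be a continuous path of pairs allowed on $D$. If $W<F_{b_\tau,l_\tau}(V)$ holds on $D$ for $\tau=0$, then it holds for all $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (\ref{limsup}), $W<V^2-l$ outside a compact subset of $D$. For large $b$ we have $m>0$, and $b^2$ exceeds the maximum of $W$ on that subset. Now use Lemma \ref{mod}(2).

(2) Let $Q_\tau=W-F_{b_\tau,l_\tau}(V)$. By (\ref{limsup}) and Lemma \ref{mod}(2), there is a compact subset of $D$ outside which $Q_\tau<0$ for all $\tau$. If the claim fails, there is therefore a first $\tau$ for which $Q_\tau$ has a zero in $D$, and for this $\tau$ we have $Q_\tau\le0$ on $D$. The set $Z$ of these zeros is compact and lies in $D\setminus\partial D$, which is an open subset of $M\setminus H$. By Lemma \ref{smp}, $Z$ is open in $M$. This is impossible, because $M$ is connected and noncompact.
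\end{proof}

When $l>0$, the sliding cannot go on all the way to $b=0$.

\begin{lem}\label{stop}
Let $0<l<k$, with $\sqrt l$ a regular value of $V$. Suppose $K(b,l)>\kappa$ for all $b\in(0,b_0]$. Then $W<F_{b_0,l}(V)$ does not hold on all of $M$.
\end{lem}

\begin{proof}
Otherwise Lemma \ref{slide} gives $W<F_{b,l}(V)$ on $M$ for all $b\in(0,b_0]$. As $b\to0$ we have $m\to0$. By Lemma \ref{mod}(3), $W$ then vanishes on the nonempty set $\{V=\sqrt l\}$, so $\sqrt l$ is a critical value.
\end{proof}

Whenever $n(n-2)l\le\kappa^2$, we put
$$ a(l)=\frac{\kappa+\sqrt{\kappa^2-n(n-2)l}}{n}. $$
This is the largest solution $b$ of $K(b,l)=\kappa$, and $K(b,l)>\kappa$ for $b>a(l)$.

\begin{lem}\label{grad}
We have $\kappa^2\ge n(n-2)k$. With $a=a(k)$,
$$ W\le F_{b,k}(V)\quad\text{on } M,\ \text{for all } b\ge a. $$
The inequality is strict at every point of $M\setminus H$, unless $b=a$ and $W\equiv F_{a,k}(V)$.
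\end{lem}

\begin{proof}
Suppose $\kappa^2<n(n-2)k$. By Sard's theorem there is $l\in(0,k)$ such that $\kappa^2<n(n-2)l$ and $\sqrt l$ is a regular value of $V$. Then $K(b,l)\ge\sqrt{n(n-2)l}>\kappa$ for every $b>0$. For large $b_0$, Lemma \ref{slide}(1) contradicts Lemma \ref{stop}.

Now let $l<k$. The pairs $(b,l)$ with $b>a(l)$ are allowed on $M$, so Lemma \ref{slide} gives $W<F_{b,l}(V)$ for all of them. Fix $b>a$ and let $l$ increase to $k$. This proves the inequality for $b>a$, and by continuity for $b=a$.

Since $M\setminus H$ is connected, Lemma \ref{smp} shows that equality at one of its points implies equality on all of $M$. In that case $K(b,k)=\kappa$, so $b=a$.
\end{proof}

We also need a strict form of this bound at the horizon, where (\ref{Qineq}) is singular. We get it by sliding separately on the two sides of the level $V=1$.

\begin{lem}\label{strict}
Suppose $W\not\equiv F_{a,k}(V)$. Then $\kappa^2>n(n-2)k$. Moreover there is $l>k$, with $n(n-2)l<\kappa^2$, such that $W\le F_{a(l),l}(V)$ on $\{V\le1\}$.
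\end{lem}

\begin{proof}
By Lemma \ref{grad}, $W<F_{b,k}(1)$ on the compact set $\{V=1\}$ for every $b\ge a$. For large $b$ we have $F_{b,l}(1)>b^2$, uniformly for $l$ near $k$. So there is $\epsilon\in(0,a)$ such that all pairs with $b\ge a-\epsilon$ and $|l-k|\le\epsilon$ are admissible and satisfy
\begin{equation}\label{level}
W<F_{b,l}(1)\quad\text{on }\{V=1\}.
\end{equation}

Suppose first that $\kappa^2=n(n-2)k$. Then $k>0$ and $na^2=(n-2)k$, and $K(\cdot,k)$ has its strict minimum $\kappa$ at $a$. Put $b_0=a-\epsilon$. Choose a positive $l\in(k-\epsilon,k)$, with $\sqrt l$ a regular value of $V$, so close to $k$ that
$$ K(b_0,l)>\kappa,\qquad nb_0^2<(n-2)l. $$

On $\{V\le1\}$ we use the following path. Start at $(b,k+\epsilon)$ with $b$ large, decrease $b$ to $b_0$, and then decrease the second parameter to $l$. On the first leg $K\ge\sqrt{n(n-2)(k+\epsilon)}>\kappa$. On the second, $K\ge K(b_0,l)>\kappa$. By (\ref{level}), the whole path is allowed on $\{V\le1\}$.

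On $\{V\ge1\}$ we use the path $(b,l)$, with $b$ decreasing from a large value to $b_0$. This set does not meet $H$, so the path is allowed by (\ref{level}) and $l<k$.

Lemma \ref{slide} now gives $W<F_{b_0,l}(V)$ on both sets, hence on $M$. Since $nb_0^2<(n-2)l$, the function $K(\cdot,l)$ is decreasing on $(0,b_0]$, and so it exceeds $\kappa$ there. This contradicts Lemma \ref{stop}.

Therefore $\kappa^2>n(n-2)k$. Choose $l\in(k,k+\epsilon)$ so close to $k$ that $n(n-2)l<\kappa^2$ and $a(l)>a-\epsilon$. By (\ref{level}), the pairs $(b,l)$ with $b>a(l)$ are allowed on $\{V\le1\}$. Apply Lemma \ref{slide} and let $b$ decrease to $a(l)$.
\end{proof}

\section{Scalar Curvature and Volume Bounds on the Horizon}

We keep the notation $a=a(k)$, and write $F=F_{a,k}$. Let $H_i$ be the components of $H$ and $\kappa_i$ their surface gravities.

\begin{lem}\label{bounds}
We have
\begin{equation}\label{scal}
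R_\gamma\ge\frac{(n-1)(n-2)k}{a^2},
\end{equation}
\begin{equation}\label{vol}
Vol(\Sigma)\le\sum_i\frac{\kappa_i}{\kappa}\,Vol(H_i)\le a^{n-1}Vol(S).
\end{equation}
Unless $W\equiv F(V)$, inequality (\ref{scal}) is strict at every point and the last inequality in (\ref{vol}) is strict.
\end{lem}

\begin{proof}
On $\Sigma$ both $W$ and $F(V)$ equal $\kappa^2$. Since $W\le F(V)$, comparing the coefficients of $V^2$ in (\ref{Wexp}) and Lemma \ref{mod}(1) gives (\ref{scal}).

If $W\not\equiv F(V)$, we make the same comparison with the function $F_{a(l),l}$ of Lemma \ref{strict}. The equation $K(a(l),l)=\kappa$ reads $(n-2)\,l\,a(l)^{-2}=2\kappa/a(l)-n$, and $a(l)<a$. Hence
$$ R_\gamma\ge(n-1)\Big(\frac{2\kappa}{a(l)}-n\Big)>(n-1)\Big(\frac{2\kappa}{a}-n\Big)=\frac{(n-1)(n-2)k}{a^2}. $$

For the volume we use a monotone flux, as in \cite{bor}. It takes the place of the Bishop--Gromov inequality in \cite{dut}. With $r$, $p$ and $m$ those of the model $(a,k)$, let
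$$ \phi(t)=\frac{1}{r^{n-1}p}=\frac1{r^n+(n-2)m}. $$
Since $dr/dt=t/p$, we have $\phi'=-nt\phi/F$. By Lemma \ref{grad},
\begin{equation}\label{div}
\operatorname{div}\big(\phi(V)\nabla V\big)=nV\phi(V)\Big(1-\frac{W}{F(V)}\Big)\ge0.
\end{equation}
As $\phi(0)=1/(\kappa a^{n-1})$, the flux entering $M$ through $H$ is
$$ a^{1-n}\sum_i\frac{\kappa_i}{\kappa}\,Vol(H_i). $$
By (\ref{drho}), for large $t$ the flux leaving $\{V\le t\}$ through $\{V=t\}$ is
$$ t^n\phi(t)\int_{\{\rho=1/t\}}|d\rho|_{\bar g}\,dA_{\bar g}. $$
This tends to $Vol(S)$, because $r/t\to1$. Integrating (\ref{div}) over $M$ proves (\ref{vol}), and shows that equality in the last inequality forces $W\equiv F(V)$.
\end{proof}

\section{Yamabe Constant of the Horizon Metric}

Inequalities (\ref{scal}) and (\ref{vol}) both contain the radius $a$, which depends on $\kappa$. It cancels in the Yamabe quotient.

\begin{lem}\label{yam}
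Suppose $R_h\equiv(n-1)(n-2)k$ with $k\le0$. If $W\not\equiv F(V)$, then $Y(\Sigma,[\gamma])>Y(S,[h])$.
\end{lem}

\begin{proof}
Let $d=n-1$. We use two elementary facts about a closed connected Riemannian manifold of dimension $d$ and a constant $c\le0$:
\begin{itemize}
\item if $R\equiv c$, then $Y=c\,Vol^{2/d}$;
\item if $R>c$ everywhere, then $Y>c\,Vol^{2/d}$.
\end{itemize}
For $d=2$ both are clear, since $Y=\int R$. For $d\ge3$, $Y$ is the infimum of
$$ \int\Big(\frac{4(d-1)}{d-2}|\nabla u|^2+Ru^2\Big) $$
over positive functions with $\|u\|_{L^{2d/(d-2)}}=1$. If $R\ge c'$ with $c'\le0$, H\"older's inequality gives $Y\ge c'\,Vol^{2/d}$. Testing with a constant function then proves the first fact. For $c<0$ the second follows by taking $c'=\min(\min R,0)>c$. For $c=0$ it follows from the Sobolev inequality.

Now apply the strict form of (\ref{scal}), and then (\ref{vol}) together with $k\le0$:
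$$ Y(\Sigma,[\gamma])>\frac{d(d-1)k}{a^2}\,Vol(\Sigma)^{2/d}\ge d(d-1)k\,Vol(S)^{2/d}=Y(S,[h]). \qedhere $$
\end{proof}

\section{Proof of the Main Theorem}

It remains to identify the spaces on which the gradient bound is an identity.

\begin{lem}\label{rigid}
If $W\equiv F_{a,k}(V)$, then $(M,g,V)$ is the Kottler black hole with parameters $(a,k)$ and conformal infinity $(S,h)$.
\end{lem}

\begin{proof}
The proper function $V$ has no critical points. The flow of $\nabla V/W$ therefore identifies $M$ with $[0,\infty)\times H$, so that $H=\Sigma$ and
$$ V=t,\qquad g=\frac{dt^2}{F(t)}+g_t. $$
In the proof of Lemma \ref{smp} we now have $x=y$, and (\ref{ode}) shows that equality holds in (\ref{boch}). So the restriction of $\nabla^2V$ to a level set is a multiple of $g_t$. By Lemma \ref{mod}(4), the multiple is $tp/r$. Hence
$$ \partial_tg_t=\frac2F\cdot\frac{tp}{r}\,g_t=\frac2r\,\frac{dr}{dt}\,g_t, $$
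and $g_t=r^2h'$ for a fixed metric $h'$ on $\Sigma$. Since $dt^2/F=dr^2/f$, we obtain
$$ g=\frac{dr^2}{f}+r^2h',\qquad V=\sqrt f. $$

Near $S$ the flow lines are the gradient lines of $\rho$ for $\bar g$, so they identify $\Sigma$ with $S$. Under this identification $h=\lim t^{-2}g_t=h'$. Finally, the tangential part of the Ricci tensor of the warped product is $Ric_h-((n-2)f+rp)h$. By (\ref{static}) it also equals $(rp-nr^2)h$. Therefore
$$ Ric_h=\big((n-2)f+2rp-nr^2\big)h=(n-2)k\,h. \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define $k\le0$ by $R_h=(n-1)(n-2)k$. By Lemmas \ref{yam} and \ref{rigid}, either $Y(\Sigma,[\gamma])>Y(S,[h])$ or $(M,g,V)$ is a Kottler black hole. For a Kottler black hole $\gamma$ is a constant multiple of $h$, so the two Yamabe constants are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
It suffices to check that $Y(\Sigma,[\gamma])\le Y(S,[h])$ in each case. Case 1 is the Gauss--Bonnet theorem, and case 5 is immediate.

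Case 2 uses the following consequence of Perelman's work: on a closed orientable hyperbolic three-manifold, no conformal class has larger Yamabe constant than the hyperbolic one; see \cite[\S93]{kl} and \cite{ail}. Case 3 uses LeBrun's theorem \cite{leb} that, on a compact complex surface with a K\"ahler--Einstein metric of negative scalar curvature, no conformal class has larger Yamabe constant than the class of that metric.

In case 4 we have $Y(S,[h])=0$. Also $Y(\Sigma,[\gamma])\le0$, because a class with positive Yamabe constant contains a metric of positive scalar curvature. Tori of all dimensions admit no such metric \cite{gl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos}]
Take $k=1$. The three inequalities are Lemma \ref{grad}, (\ref{scal}) and (\ref{vol}). If $W\not\equiv F_{a,1}(V)$, all three are strict by Lemmas \ref{strict} and \ref{bounds}. Otherwise Lemma \ref{rigid} applies.
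\end{proof}

\begin{thebibliography}{99}

\bibitem{ail} K. Akutagawa, M. Ishida and C. LeBrun, \emph{Perelman's invariant, Ricci flow, and the Yamabe invariants of smooth manifolds}, Arch. Math. 88 (2007).

\bibitem{and} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008); arXiv:math/0105243.

\bibitem{bs} R. Beig and W. Simon, \emph{On the uniqueness of static perfect-fluid solutions in general relativity}, Comm. Math. Phys. 144 (1992).

\bibitem{bn} H. Berestycki and L. Nirenberg, \emph{On the method of moving planes and the sliding method}, Bol. Soc. Brasil. Mat. 22 (1991).

\bibitem{bor} S. Borghini, \emph{Static black hole uniqueness for nonpositive masses}, Nonlinear Anal. 220 (2022).

\bibitem{bgh} W. Boucher, G. W. Gibbons and G. T. Horowitz, \emph{Uniqueness theorem for anti-de Sitter spacetime}, Phys. Rev. D 30 (1984).

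\bibitem{bm} G. L. Bunting and A. K. M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation 19 (1987).

\bibitem{cyz} S.-Y. A. Chang, P. Yang and R. Zhang, \emph{On the Poincar\'e--Einstein manifolds with cylindrical conformal infinity}, arXiv:2509.20325.

\bibitem{cs} P. T. Chru\'sciel and W. Simon, \emph{Towards the classification of static vacuum spacetimes with negative cosmological constant}, J. Math. Phys. 42 (2001).

\bibitem{dut} S. Dutta, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, arXiv preprint, January 2008.

\bibitem{dj} S. Dutta and M. Javaheri, \emph{Rigidity of conformally compact manifolds with the round sphere as the conformal infinity}, Adv. Math. 224 (2010).

\bibitem{gl} M. Gromov and H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. 111 (1980).

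\bibitem{hw} B. Harvie and Y.-K. Wang, preprint on Minkowski inequalities and black hole uniqueness for the Kottler metrics, arXiv, 2025.

\bibitem{hp} S. W. Hawking and D. N. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. 87 (1983).

\bibitem{isr} W. Israel, \emph{Event horizons in static vacuum space-times}, Phys. Rev. 164 (1967).

\bibitem{kl} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).

\bibitem{leb} C. LeBrun, \emph{Kodaira dimension and the Yamabe problem}, Comm. Anal. Geom. 7 (1999).

\bibitem{ln} D. A. Lee and A. Neves, \emph{The Penrose inequality for asymptotically locally hyperbolic spaces with nonpositive mass}, Comm. Math. Phys. 339 (2015).

\bibitem{lqs} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).

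\bibitem{qin} J. Qing, \emph{On the uniqueness of AdS space-time in higher dimensions}, Ann. Henri Poincar\'e 5 (2004).

\bibitem{st} Y. Shi and G. Tian, \emph{Rigidity of asymptotically hyperbolic manifolds}, Comm. Math. Phys. 259 (2005).

\bibitem{wan} X. Wang, \emph{On the uniqueness of the AdS spacetime}, Acta Math. Sin. (Engl. Ser.) 21 (2005).

\end{thebibliography}

\end{document}
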